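\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{main}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On accumulation of Fisher zeros of tori at the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zeros in the complex temperature plane of partition functions of ferromagnets on tori converging to $\Z^d$. We prove that for the Ising, Potts and XY models these zeros pinch the real axis at the critical point, in every dimension $d\ge2$ and for tori of every shape. This includes the three-dimensional Ising model and the Berezinskii--Kosterlitz--Thouless transition, and it does not require knowing that the free energy is singular. For the Ising model on tori whose size is subexponential in the shortest side, the critical point is the only positive accumulation point. This confirms in all dimensions the picture proposed by Fisher in 1965.
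\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\nu$ be a probability measure on the unit sphere of $\R^N$. The partition function of the associated \emph{spin model} on a finite graph $G=(V,E)$ is the entire function
\[
Z_G(\beta)=\int\exp\Big(\beta\sum_{xy\in E}S_x\cdot S_y\Big)\prod_{x\in V}d\nu(S_x),
\]
and its zeros are called \emph{Fisher zeros}. If $\nu$ is uniform on the $q\ge2$ vertices of a regular simplex in $\R^{q-1}$ we obtain the $q$-state \emph{Potts model}, which for $q=2$ is the \emph{Ising model}. If $\nu$ is uniform on the circle we obtain the \emph{XY model}.

Fix $d\ge2$. On $\Z^d$ each of these models has a critical point $\beta_c\in(0,\infty)$, defined as the supremum of those $\beta$ for which the two-point function decays exponentially. For the Potts model this is also where spontaneous magnetization sets in \cite{ABF,DRT}. For the planar XY model it is the Berezinskii--Kosterlitz--Thouless point \cite{FS}. By a \emph{torus} we mean a product of cycles $\T=\Z_{\ell_1}\times\dots\times\Z_{\ell_d}$ with all $\ell_i\ge3$. We write $|\T|$ for its number of vertices and $\ell(\T)$ for its shortest side. We prove the following.

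\begin{main}
Let $d\ge2$.
\begin{enumerate}
\item Consider the Ising, Potts or XY model. For every $\varepsilon>0$ there is a $c>0$ such that for every torus $\T$ with $\ell(\T)$ sufficiently large, $Z_\T$ has at least $c\,\ell(\T)$ zeros within distance $\varepsilon$ of $\beta_c$.
\item Consider the Ising model, or the Potts model with $d=2$. Along any subexponential sequence of tori, $\beta_c$ is the only point of $(0,\infty)$ at which the zeros accumulate.
\end{enumerate}
\end{main}

Here zeros are counted with multiplicity, and a sequence $(\T_k)$ is \emph{subexponential} if $\log|\T_k|=o(\ell(\T_k))$. Cubical tori of growing size are the basic example. The first part is our principal contribution. It puts no condition on the parity or on the relative size of the sides.

\subsection{Motivation from statistical physics}
Yang and Lee \cite{YL} showed that the pressure
\[
p(\beta)=\lim_{\ell(\T)\to\infty}p_\T(\beta),\qquad p_\T(\beta)=\frac{\log Z_\T(\beta)}{|\T|},
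\]
is analytic at every real parameter that has a zero-free neighborhood. Fisher \cite{Fis} observed that the temperature zeros of the planar Ising model approach the positive axis exactly at $\beta_c$, and proposed this as the way in which a critical point appears in finite volume. Since the work of Itzykson, Pearson and Zuber \cite{IPZ}, following the zeros of finite tori has been a standard numerical method for locating critical points and estimating exponents. The method presupposes that the zeros do converge to $\beta_c$.

By the theorem of Yang and Lee, this holds whenever $p$ is known to be singular at $\beta_c$. Examples are the planar Ising model \cite{Ons} and Potts models with a first-order transition \cite{KS,DGHMT}. For first-order transitions accessible to contour methods the zeros are described precisely in \cite{BBCKK}. However, we know of no proof that $p$ is singular at $\beta_c$ for the three-dimensional Ising model or for the XY model, and to our knowledge accumulation of the zeros was open in these cases. A singularity is not a formal consequence of a phase transition: the space-time Gibbs measures of a probabilistic cellular automaton can undergo a transition while their pressure vanishes identically \cite{LMS}.

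\subsection{Relation to earlier work}
Much more is known about the absence of zeros. Liu, Sinclair and Srivastava \cite{LSS} proved zero-freeness for the Ising model on bounded degree graphs up to the threshold of the regular tree. Ott \cite{OttA,OttB} used Glauber dynamics and a cluster expansion to prove that the Ising pressure on $\Z^d$ is analytic at every $\beta\ne\beta_c$. D'Alimonte and Gassmann \cite{DG} recently obtained analyticity of local observables and of the magnetization, and D'Alimonte and Lammers \cite{DL} proved that the XY pressure is analytic on $[0,\beta_c)$. These results do not address $\beta_c$ itself. The second part of the Main Theorem is a finite-volume form of Ott's theorem, and its proof follows his strategy. We include it in order to cover all subexponential tori.

Several results derive decay of correlations from zero-freeness \cite{DS,HMS,Gam,Reg}. They assume that zeros remain absent under changes of the boundary condition, of the graph, or of individual interactions. They therefore do not produce zeros of the single function $Z_\T$. The argument of Penrose and Lebowitz \cite{PL}, who propagate a spectral gap of the transfer matrix through a zero-free region by subharmonicity, is closer to ours. It uses zero-freeness of arbitrarily long cylinders with a fixed cross-section, which is again not information about a given sequence of tori.

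\subsection{Proof techniques}
We use two ideas from the work of de Boer, Buys, Peters and Regts \cite{BBPR} on the independence polynomial of tori.

\subsubsection{Spreading an exponentially small error}
The key step in \cite[Section 4]{BBPR} concerns two partition functions that are zero-free on a disk and agree to order proportional to $\ell(\T)$ at its center. By the maximum principle they are exponentially close on a smaller disk. There this is used to exclude zeros, whereas we use it to produce them. Below $\beta_c$ the correction $p_\T-p$ is exponentially small in $\ell(\T)$. We show that if there were only $o(\ell(\T))$ zeros near $\beta_c$, then the correction would stay exponentially small across $\beta_c$.

To reach a contradiction we prove a lower bound for $p_\T-p$ in terms of the two-point function (Lemma~\ref{lem:casimir}), valid for every spin model and every torus. It rests on Gaussian domination \cite{FSS} and on the principle that mutual information controls correlations, for which see for example \cite{WVHC}.

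\subsubsection{Large clusters as a single polymer}
Above $\beta_c$, defects that wrap around the torus interact at arbitrary distances. As is done for large contours in \cite{BBPR}, we treat their union as one disconnected object. Each of its components has size at least proportional to $\ell(\T)$, which on a subexponential torus pays for the choice of its position.

\subsection{Questions for future work}
A singularity of $p$ at $\beta_c$ would force the number of nearby zeros to be of order $|\T|$. Our lower bound is much smaller, and we do not prove that $p$ is singular.

\begin{question}
For the Ising model with $d=3$, does every neighborhood of $\beta_c$ contain at least $c|\T|$ zeros of $Z_\T$?
\end{question}

Sections~\ref{sec:corrections} and~\ref{sec:few} apply to all spin models, but the identification of the accumulation point uses correlation inequalities.

\begin{question}
Does the first part of the Main Theorem hold for the classical Heisenberg model with $d\ge3$?
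\end{question}

\subsection{Organization of the paper}
Section~\ref{sec:corrections} shows that small finite-size corrections force decay of correlations, and Section~\ref{sec:few} shows that few zeros force small corrections. The two parts of the Main Theorem are proved in Sections~\ref{sec:critical} and~\ref{sec:away}.

Throughout, $\av{\cdot}_G$ is the Gibbs expectation on $G$, $|x|$ is the supremum norm of $x\in\Z^d$, $\Lambda_n=\{x:|x|\le n\}$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$. The positive constants $C,c$ may change from line to line and never depend on the torus.

\section{Finite-size corrections and decay of correlations}\label{sec:corrections}

In this section $\nu$ is arbitrary and $\beta>0$ is fixed.

\subsection{The transfer operator}
Let $Q$ be a $(d-1)$-dimensional torus. For a configuration $s$ on $Q$ put $H(s)=\sum_{xy\in E(Q)}s_x\cdot s_y$. Let $K$ be the operator on $L^2(\nu^Q)$ with kernel
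\[
K(s,s')=\exp\Big(\tfrac\beta2H(s)+\beta\sum_{y\in Q}s_y\cdot s'_y+\tfrac\beta2H(s')\Big).
\]
Expanding the exponential of the middle term shows that $K$ is positive semidefinite. The kernel is bounded and bounded away from zero. Hence the eigenvalues satisfy $\lambda_0>\lambda_1\ge\dots\ge0$, and $\lambda_0$ has a positive normalized eigenfunction $\psi$. For $m\ge3$ we have
\begin{equation}\label{eq:trace}
Z_{\Z_m\times Q}(\beta)=\Tr K^m=\sum_i\lambda_i^m .
\end{equation}

\begin{lemma}\label{lem:monotone}
The quantity $p_\T(\beta)$ is non-increasing in each side length of $\T$. In particular the limit $p(\beta)$ exists and equals $\inf_\T p_\T(\beta)$.
\end{lemma}

\begin{proof}
The norm $(\sum_i\lambda_i^m)^{1/m}$ is non-increasing in $m$, and $p_\T\ge-d\beta$.
\end{proof}

Since $|p_\T'|\le d$, the function $p$ is continuous.

Now take $Q=Q_L=\Z_L^{d-1}$ with $L$ even. As $m\to\infty$ the Gibbs measures on $\Z_m\times Q_L$ converge to a measure $\av{\cdot}_L$ on the cylinder $\Z\times Q_L$. Under it each slice $X_n=(S_{(n,y)})_{y\in Q_L}$ has law $\pi=\psi^2\nu^{Q}$. For $n\ge1$ the pair $(X_0,X_n)$ has density
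\begin{equation}\label{eq:density}
k_n(s,s')=\frac{K^n(s,s')}{\lambda_0^n\,\psi(s)\psi(s')}
\end{equation}
with respect to $\pi\otimes\pi$. The operator $K/\lambda_0$ commutes with the translations of $Q_L$. Let $\mu_L$ be their joint spectral measure for the unit vector $s\mapsto s_0\psi(s)$. It is a probability measure on $[0,1]\times(\R/2\pi\Z)^{d-1}$, and
\[
\av{S_0\cdot S_{(n,y)}}_L=\int\lambda^{|n|}e^{i\theta\cdot y}\,d\mu_L(\lambda,\theta).
\]

\begin{definition}
Let $\mu$ be a weak limit of $\mu_L$ along a sequence of even $L\to\infty$. We define
\[
G^{\rm per}(n,y)=\int\lambda^{|n|}e^{i\theta\cdot y}\,d\mu,
\qquad
g(n)=\int\lambda^n\sum_{j=1}^{d-1}(2-2\cos\theta_j)\,d\mu .
\]
\end{definition}

\subsection{A lower bound on the correction}
Orient the edges in the positive coordinate directions, and write $\nabla_eS=S_y-S_x$ for $e=(x,y)$. Gaussian domination \cite{FSS} states that on a torus with even sides
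\begin{equation}\label{eq:GD}
\Big\langle\exp\sum_eh_e\cdot\nabla_eS\Big\rangle\le\exp\Big(\frac1{2\beta}\sum_e\|h_e\|^2\Big)
\end{equation}
for all vectors $h_e\in\R^N$. Letting $m\to\infty$ through even values, we see that \eqref{eq:GD} also holds for $\av{\cdot}_L$ when $h$ has finite support.

\begin{lemma}\label{lem:casimir}
Let $\T$ be a torus and let $n=\lceil\ell(\T)/2\rceil$. Then
\[
p_\T(\beta)-p(\beta)\ge\frac{\beta\,g(n)^2}{16(d-1)n}.
\]
\end{lemma}

\begin{proof}
Let $L$ be even and at least the longest side of $\T$, and let $Q=Q_L$. Lemma~\ref{lem:monotone} gives $p_{\Z_{2n}\times Q}\le p_\T$ and $|Q|^{-1}\log\lambda_0=\lim_mp_{\Z_m\times Q}\ge p$. By \eqref{eq:trace} and \eqref{eq:density} it follows that
\begin{equation}\label{eq:info}
\log\int k_n^2\,d\pi\,d\pi=\log\sum_i(\lambda_i/\lambda_0)^{2n}\le2n|Q|\,(p_\T-p).
\end{equation}
For $a\ge0$ let $F(s,s')=a\sum_{e\in E(Q)}\nabla_es\cdot\nabla_es'$. Then $\av{F(X_0,X_n)}_L=a|Q|g_L(n)$, where $g_L$ is defined as $g$ is, with $\mu_L$ in place of $\mu$. The inequalities of Jensen and Cauchy--Schwarz give
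\[
e^{2a|Q|g_L(n)}\le\Big(\int k_ne^F\,d\pi\,d\pi\Big)^2\le\int k_n^2\,d\pi\,d\pi\cdot\int e^{2F}\,d\pi\,d\pi .
\]
For fixed $s'$ we apply \eqref{eq:GD} with $h_e=2a\nabla_es'$ on the $(d-1)|Q|$ edges of one slice. Since $\|h_e\|\le4a$, the last integral is at most $\exp(8a^2(d-1)|Q|/\beta)$. Together with \eqref{eq:info} this yields
\[
2a\,g_L(n)-8a^2(d-1)/\beta\le2n\,(p_\T-p).
\]
Take $a=\beta g_L(n)/(8(d-1))$ and let $L\to\infty$ along the chosen sequence.
\end{proof}

\begin{prop}\label{prop:gap}
Let $\kappa>0$. Suppose that $p_\T(\beta)-p(\beta)\le e^{-\kappa\ell(\T)}$ along some sequence of tori with $\ell(\T)\to\infty$. Then there is an $M\ge0$ such that
\[
|G^{\rm per}(n,y)-M|\le e^{-\kappa|n|}\qquad\text{for all }(n,y)\in\Z\times\Z^{d-1}.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:casimir} we have $g(n)\le C\sqrt n\,e^{-\kappa n}$ for infinitely many $n$. The integrand defining $g$ is non-negative, so $\mu\{\lambda>e^{-\kappa},\ \theta\ne0\}=0$.

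Let $A\subset\Z^{d-1}$ be a cube. In \eqref{eq:GD} take $h_e$ equal to a small multiple of a basis vector on the edges from $(0,y)$ to $(1,y)$ with $y\in A$, and zero elsewhere. Compare the second order terms, sum over the $N$ basis vectors and let $L\to\infty$. This gives
\[
\int2(1-\lambda)\,\Big|\frac1{|A|}\sum_{y\in A}e^{i\theta\cdot y}\Big|^2d\mu\le\frac N{\beta|A|}.
\]
Letting $A$ grow we find $\mu\{\lambda<1,\ \theta=0\}=0$. Thus $\mu$ is supported on $\{\lambda\le e^{-\kappa}\}\cup\{(1,0)\}$, and we can take $M=\mu\{(1,0)\}$.
\end{proof}

\section{Few zeros imply small corrections}\label{sec:few}

We now adapt the maximum principle argument of \cite[Section 4]{BBPR}. We replace agreement to high order at a point by closeness on an interval, and we allow a small number of zeros. The measure $\nu$ is still arbitrary.

\begin{prop}\label{prop:spread}
Let $0<8r<\beta_0$, and let $(\T_k)$ be tori with $\ell_k:=\ell(\T_k)\to\infty$. Suppose that
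\begin{enumerate}
\item the number $n_k$ of zeros of $Z_{\T_k}$ with $|\beta-\beta_0|<8r$ is $o(\ell_k)$;
\item on $[\beta_0-2r,\beta_0-r]$ the function $p$ is differentiable and $|p_{\T_k}-p|+|p'_{\T_k}-p'|\le Ce^{-c\ell_k}$.
\end{enumerate}
Then $p$ is analytic in a neighborhood of $I=[\beta_0-r,\beta_0+r]$, and there is a $\kappa>0$ such that $p_{\T_k}-p\le e^{-\kappa\ell_k}$ on $I$ for all large $k$.
\end{prop}

\begin{proof}
Write $V_k=|\T_k|$, $f_k(z)=Z_{\T_k}(\beta_0+rz)$ and $D_s=\{|z|<s\}$. Then $|f_k|\le e^{CV_k}$ on $D_8$ and $f_k(0)\ge e^{-CV_k}$. Let $P_k(z)=\prod_j(z-z_j)$, where $z_j$ runs over the $n_k$ zeros of $f_k$ in $D_8$. These come in non-real conjugate pairs, so $P_k>0$ on $\R$. We can therefore write
\[
f_k=P_k\,e^{V_kh_k},
\]
with $h_k$ holomorphic on $D_8$ and real on the real axis.

By Chebyshev's theorem, a monic polynomial of degree $n$ has modulus at least $4^{-n}$ somewhere on any interval of length one. We apply this to $\prod_j(s-|z_j|)$. It follows that every interval of length one in $(0,\infty)$ contains a radius $s$ for which
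\begin{equation}\label{eq:circle}
|P_k(z)|\ge4^{-n_k}\qquad\text{whenever }|z|=s .
\end{equation}

We first prove analyticity. By \eqref{eq:circle} with $s\in[6,7]$ and the maximum principle, $\re h_k\le C$ on $D_6$. Since $P_k(0)\le8^{n_k}$, we also have $h_k(0)\ge-C$. By the Borel--Carath\'eodory inequality the $h_k$ are uniformly bounded on $D_5$. Let $h$ be a subsequential limit. On $(-5,5)$ we have
\[
p_{\T_k}(\beta_0+rz)=h_k(z)+V_k^{-1}\log P_k(z),
\]
and the last term has $L^1$-norm at most $Cn_k/V_k\to0$. Hence $p(\beta_0+rz)=h(z)$ almost everywhere on $(-5,5)$, and by continuity everywhere.

Next consider
\[
\Phi_k=P_k\cdot\Big(\frac{f_k'}{V_kf_k}-h'\Big)=\frac{P_k'}{V_k}+P_k\cdot(h_k'-h').
\]
This function is holomorphic on $D_5$ and bounded by $C\,12^{n_k}$ on $\overline{D_4}$. By assumption (2) it is bounded by $C\,12^{n_k}e^{-c\ell_k}$ on $[-2,-1]$. The harmonic measure of this segment in $D_4\setminus[-2,-1]$ is at least some absolute constant $\vartheta>0$ on $\overline{D_2}$. The two-constants theorem thus gives
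\[
|\Phi_k|\le C\,12^{n_k}e^{-\vartheta c\ell_k}\qquad\text{on }\overline{D_2}.
\]

Choose $s_k\in[1,2]$ satisfying \eqref{eq:circle}, and let $u_k=V_k^{-1}\log|f_k|-\re h$. On the circle $|z|=s_k$ the gradient of $u_k$ has length
\[
|\Phi_k/P_k|\le C\,48^{n_k}e^{-\vartheta c\ell_k}.
\]
By assumption (2) we have $|u_k(-s_k)|\le Ce^{-c\ell_k}$. Integrating along the circle, we get $u_k\le C\,48^{n_k}e^{-\vartheta c\ell_k}$ on all of it. As $u_k$ is subharmonic, the same bound holds on $[-1,1]$, where $u_k(z)=(p_{\T_k}-p)(\beta_0+rz)$. Since $n_k=o(\ell_k)$, we may take $\kappa=\vartheta c/2$.
\end{proof}

\section{Zeros at the critical point}\label{sec:critical}

In this section the model is the Potts model, with $q\ge2$, or the XY model.

\subsection{Correlation inequalities}
For these models $\av{S_x\cdot S_y}_G$ is non-negative, and it does not decrease when the coupling on an edge is increased. In particular it does not decrease when edges are added or vertices are identified. We refer to this as \emph{monotonicity}. For the XY model it is Ginibre's inequality \cite{Gin}. For the Potts model it follows from the identity $\av{S_x\cdot S_y}_G=\phi_G(x\leftrightarrow y)$ and the comparison inequalities \cite[Chapters 1 and 3]{Gri}. Here $\phi_G$ is the \emph{random-cluster measure}, which gives a set $\omega$ of open edges with $k(\omega)$ components a weight proportional to
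\begin{equation}\label{eq:FK}
v^{|\omega|}q^{k(\omega)},\qquad v=v(\beta)=e^{\beta q/(q-1)}-1 .
\end{equation}
We write $\phi^0_\Lambda,\phi^1_\Lambda$ for the free and wired measures on a box $\Lambda$, and $\phi^0,\phi^1$ for their limits on $\Z^d$.

Let $\av{\cdot}^w_{\Lambda_n}$ be the spin model on $\Lambda_n$ with $\partial\Lambda_n$ identified to a single vertex $\partial$. We define
\[
G_\beta(x)=\sup_n\av{S_0\cdot S_x}_{\Lambda_n},\qquad m_n(\beta)=\av{S_0\cdot S_\partial}^w_{\Lambda_n},\qquad m(\beta)=\inf_nm_n(\beta).
\]
The function $G_\beta$ is the two-point function in the definition of $\beta_c$. The finite-volume quantities are continuous and non-decreasing in $\beta$. Hence $G_\beta(x)$ is left-continuous and $m(\beta)$ is right-continuous.

\begin{lemma}\label{lem:sharp}
If $\beta<\beta_c$ then $m_n(\beta)\le Ce^{-cn}$. For the Potts model $m(\beta)>0$ when $\beta>\beta_c$. For the XY model $G_{\beta_c}$ does not decay exponentially.
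\end{lemma}

\begin{proof}
For the Potts model this is the sharpness theorem of \cite{DRT}. For the XY model put $\varphi_j(\beta)=\sum_{u\in\partial\Lambda_j}\av{S_0\cdot S_u}_{\Lambda_j}$. For $n>j$, the Lieb--Rivasseau inequality \cite{Lie,Riv} and monotonicity give
\[
m_n\le\sum_{u\in\partial\Lambda_j}\av{S_0\cdot S_u}_{\Lambda_j}\av{S_u\cdot S_\partial}^w_{\Lambda_n}\le\varphi_j\,m_{n-j}.
\]
We also have $G_\beta(x)\le m_{|x|}$. So if $\varphi_j(\beta)<1$ for some $j$, then both $m_n$ and $G_\beta$ decay exponentially. Conversely, exponential decay of $G_\beta$ implies that $\varphi_j(\beta)<1$ for large $j$. This condition is open in $\beta$, so it holds precisely on $[0,\beta_c)$.
\end{proof}

\subsection{Corrections below the critical point}

\begin{lemma}\label{lem:sub}
Let $\beta_1<\beta_c$. On $[0,\beta_1]$ the pressure is differentiable, and every torus satisfies $|p_\T-p|+|p'_\T-p'|\le Ce^{-c\ell(\T)}$ there.
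\end{lemma}

\begin{proof}
Let $y$ be a neighbor of $0$, and let $n\ge2$ with $2n+1\le\ell(\T)$. By monotonicity $\av{S_0\cdot S_y}_\T$ lies between $\av{S_0\cdot S_y}_{\Lambda_{n-1}}$ and $\av{S_0\cdot S_y}^w_{\Lambda_n}$. We claim that
\begin{equation}\label{eq:energy}
\av{S_0\cdot S_y}^w_{\Lambda_n}\le\av{S_0\cdot S_y}_{\Lambda_{n-1}}+2m_{n-1}.
\end{equation}
Assume the claim. We have $p_\T'=\sum_{i=1}^d\av{S_0\cdot S_{e_i}}_\T$ and $m_{n-1}(\beta)\le m_{n-1}(\beta_1)$. Lemma~\ref{lem:sharp} therefore gives $|p'_\T-p'_{\T'}|\le Ce^{-c\ell(\T)}$ on $[0,\beta_1]$ whenever $\ell(\T')\ge\ell(\T)$. Since $p_\T(0)=0$, the lemma follows by letting $\ell(\T')\to\infty$.

For the Potts model, the left side of \eqref{eq:energy} is at most $m_n+\phi^1_{\Lambda_n}(0\leftrightarrow y,\ 0\not\leftrightarrow\partial)$. Given the cluster of $\partial$, the rest of the configuration has the free law on a subgraph of $\Lambda_{n-1}$. So the second term is at most $\av{S_0\cdot S_y}_{\Lambda_{n-1}}$.

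For the XY model we argue in the spirit of \cite{MMP}. By rotation invariance we may fix $S_\partial=(1,0)$. The wired model becomes the model on $\Lambda_{n-1}$ with non-negative fields acting on the first coordinates $S^1_z$. We denote its expectation by $\av{\cdot}^w$. For all such fields the covariance of $S^2_0S^2_y$ and $S^1_z$ is non-positive \cite{Dun}. Switching the fields off thus gives $2\av{S^2_0S^2_y}^w\le\av{S_0\cdot S_y}_{\Lambda_{n-1}}$. With $A=(S^1+S^2)/\sqrt2$ and $B=(S^1-S^2)/\sqrt2$ we have
\[
S_0\cdot S_y=2S^2_0S^2_y+A_0B_y+B_0A_y .
\]
Given all the $A_z$, the signs of the $B_z$ form a ferromagnetic Ising model with non-negative fields. The conditional mean of $B_y$ is therefore non-negative, and
\[
\av{A_0B_y}^w\le\av{B_y}^w=\av{S^1_y}^w/\sqrt2\le m_{n-1}.
\]
The same bound holds for $\av{B_0A_y}^w$, which proves \eqref{eq:energy}.
\end{proof}

\subsection{Proof of accumulation}

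\begin{theorem*}[First part of Main Theorem]
For every $\varepsilon>0$ there is a $c>0$ such that $Z_\T$ has at least $c\,\ell(\T)$ zeros with $|\beta-\beta_c|<\varepsilon$ whenever $\ell(\T)$ is sufficiently large.
\end{theorem*}

\begin{proof}
Suppose not. Then there are $r\in(0,\beta_c/8)$ and tori $\T_k$ with $\ell(\T_k)\to\infty$ such that $Z_{\T_k}$ has $o(\ell(\T_k))$ zeros within distance $8r$ of $\beta_c$. By Lemma~\ref{lem:sub} we can apply Proposition~\ref{prop:spread} with $\beta_0=\beta_c$. So $p$ is analytic near $I=[\beta_c-r,\beta_c+r]$, and Proposition~\ref{prop:gap} applies at every $\beta\in I$ with one and the same $\kappa>0$.

Monotonicity gives $G_\beta\le G^{\rm per}$. It also gives $G^{\rm per}(x)\le m_n^2$ for $|x|>2n$. Indeed, identify all vertices outside $\Lambda_{n-1}\cup(x+\Lambda_{n-1})$. Given the spin $s$ of the resulting vertex, $S_0$ and $S_x$ are independent, and by symmetry both have mean $m_ns$. It follows that the constant $M$ of Proposition~\ref{prop:gap} is at most $m(\beta)^2$. As $G_\beta$ is invariant under permutations of the coordinates, we obtain
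\begin{equation}\label{eq:uniform}
G_\beta(x)\le m(\beta)^2+e^{-\kappa|x|}\qquad(\beta\in I,\ x\in\Z^d).
\end{equation}
For $\beta<\beta_c$ we have $m(\beta)=0$. By left-continuity $G_{\beta_c}(x)\le e^{-\kappa|x|}$. For the XY model this contradicts Lemma~\ref{lem:sharp}.

For the Potts model, differentiability of the pressure implies that $\phi^0=\phi^1$ for $\beta\in I$ \cite[Theorem 4.63]{Gri}. Moreover $m(\beta)=\phi^1(0\leftrightarrow\infty)$ and $G_\beta(x)=\phi^0(0\leftrightarrow x)$ \cite[Chapter 5]{Gri}. Hence
\[
m(\beta)\le\sum_{|x|=n}G_\beta(x)\qquad(\beta\in I,\ n\ge1).
\]
At $\beta_c$ this shows that $m(\beta_c)=0$. So $m(\beta)\to0$ as $\beta\downarrow\beta_c$, while $m(\beta)>0$ for $\beta>\beta_c$. For such $\beta$, \eqref{eq:uniform} gives $m\le Cn^{d-1}(m^2+e^{-\kappa n})$. The choice $n=\lceil2\kappa^{-1}\log(1/m)\rceil$ leads to
\[
1\le C\,m\,\big(1+\log(1/m)\big)^{d-1},
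\]
which is false for small $m$.
\end{proof}

\section{Absence of zeros away from the critical point}\label{sec:away}

The second part of the Main Theorem will follow from the next result.

\begin{theorem}\label{thm:away}
Consider the Potts model at $\beta>0$. Suppose that either $\beta<\beta_c$, or $\beta>\beta_c$ and at least one of $q$ and $d$ equals $2$. Then there are $\varepsilon,c>0$ such that $Z_\T(\beta')\ne0$ whenever $|\beta'-\beta|<\varepsilon$ and $|\T|\le e^{c\ell(\T)}$.
\end{theorem}

We fix such a $\beta$. Up to a non-vanishing factor, $Z_\T(\beta')$ is the sum of the weights \eqref{eq:FK} at $\beta'$. Writing $e^z=v(\beta')/v(\beta)$, it therefore suffices to show that
\begin{equation}\label{eq:goal}
\phi_\T\big[e^{z|\omega|}\big]\ne0
\end{equation}
for all $z$ in a disk around $0$ that does not depend on $\T$. Only finitely many tori with $|\T|\le e^{c\ell(\T)}$ have a given shortest side, so we may assume that $\ell(\T)$ is large.

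\subsection{Two properties of the random-cluster model}

\begin{definition}
Let $R\ge2$. Let $B\subset B^+$ be boxes with sides in $[R,2R)$ and $[3R,6R)$ respectively. A path is \emph{long} if its diameter in the supremum norm is at least $R/2$. For $\beta<\beta_c$, a configuration is \emph{regular} if $B^+$ contains no long open path. For $\beta>\beta_c$, it is \emph{regular} if $B$ contains a long open path and any two long open paths in $B^+$ are joined by an open path in $B^+$. It is \emph{robust} if it is regular and remains so when any single edge is closed.
\end{definition}

We use the following known estimates.
\begin{enumerate}
\item[(W)] $\delta(j):=\max_{e\ni0}\big(\phi^1_{\Lambda_j}(e\text{ open})-\phi^0_{\Lambda_j}(e\text{ open})\big)\le Ce^{-cj}$.
\item[(R)] $\phi^0(\text{not regular})\le Ce^{-cR}$, uniformly in $B$ and $B^+$.
\end{enumerate}
For $\beta<\beta_c$ both follow from Lemma~\ref{lem:sharp}; for (W) one conditions on the cluster of the boundary as in the proof of \eqref{eq:energy}. For $\beta>\beta_c$ and $d=2$ the dual model is subcritical \cite{BD}. This gives (W) by duality and (R) by \cite{CM}. For $\beta>\beta_c$, $q=2$ and $d\ge3$, (R) is \cite[Theorem 3.1]{Pis} combined with \cite{Bod}. In that case it is proved in \cite{DGR} that $|\phi^0(\mathcal A\mid\mathcal B)-\phi^0(\mathcal A)|\le e^{-cj}$ if $\mathcal A$ depends on the edges in $\Lambda_j$ and $\mathcal B$ on the edges outside $\Lambda_{2j}$. Conditioning the edges surrounding $\Lambda_{2j}$ to be all open or all closed gives (W).

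Closing an edge changes probabilities by a bounded factor. A union bound thus turns (R) into
\begin{equation}\label{eq:robust}
\phi^0(\text{not robust})\le CR^de^{-cR}.
\end{equation}

\subsection{Glauber dynamics}
Give each edge a Poisson clock of rate one whose rings carry independent uniform marks in $[0,1]$. When $e$ rings and its endpoints are connected without using $e$, we declare $e$ open if and only if the mark is below $v/(1+v)$. If they are not so connected, we use the threshold $v/(q+v)$. The random-cluster measure is stationary for this chain, and the update is monotone in the configuration and in the boundary condition.

The \emph{upper chain} of a box has wired boundary and starts with all edges open. The \emph{lower chain} has free boundary and starts with all edges closed. From their starting time onwards, every chain on a larger graph that uses the same clocks and marks lies between these two on the edges of the box.

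Let $\rho(n,t)$ be the maximum over $e\ni0$ of the probability that the two chains of $\Lambda_n$ differ at $e$ at time $t$. It is non-increasing in $n$ and in $t$, and it tends to $\delta(n)$ as $t\to\infty$. The next lemma is an argument of Martinelli and Olivieri \cite{MO}; see \cite{HS} for the random-cluster model.

\begin{lemma}\label{lem:MO}
There are $n_0$, $t_0$ and $a<1$ such that $\rho(2^kn_0,2^kt_0)\le a^{(3/2)^k}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
We first show that for $1\le j\le n$
\begin{equation}\label{eq:MO}
\rho(2n,2t)\le Cj^d\rho(n,t)^2+\delta(j).
\end{equation}
Let $X^\pm$ be the upper and lower chains of $\Lambda_{2n}$. Let $X$ be the stationary chain with law $\phi^0_{\Lambda_{2n}}$, so that $X^-\le X\le X^+$. Let $\mathcal A$ be the event that $X^+_t=X^-_t$ on $\Lambda_j$. Then $\PP(\mathcal A^c)\le Cj^d\rho(n,t)$. Given the history up to time $t$, the chains differ at $e$ at time $2t$ with probability at most $\rho(n,t)$. This accounts for the first term.

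Now start a wired chain $Y^+$ and a free chain $Y^-$ on $\Lambda_j$ at time $t$, both from the restriction of $X_t$. We always have $Y^-\le Y^+$, and on $\mathcal A$ these chains enclose $X^\pm$. Their initial law lies stochastically between $\phi^0_{\Lambda_j}$ and $\phi^1_{\Lambda_j}$. So the law of $Y^+_{2t}$ is below $\phi^1_{\Lambda_j}$, and that of $Y^-_{2t}$ is above $\phi^0_{\Lambda_j}$. They therefore differ at $e$ with probability at most $\delta(j)$, which proves \eqref{eq:MO}.

Put $a_k=a^{(3/2)^k}$ and $j_k=\lceil2c^{-1}\log(1/a_k)\rceil$, with $c$ as in (W). Then $j_k\le2^kj_0$ and $\delta(j_k)\le Ca_k^2$. Take $a$ so small that $Cj_k^da_k^2+\delta(j_k)\le a_{k+1}$ for all $k$. Let $n_0=j_0$ and choose $t_0$ with $\rho(n_0,t_0)\le a$. The lemma follows from \eqref{eq:MO} by induction.
\end{proof}

\subsection{Good and bad sites}
Let $R=2^kn_0$ and $t=2^kt_0$, with $k$ to be chosen. Cut each cycle of $\T$ into intervals with lengths in $[R,2R)$. This partitions $\T$ into \emph{blocks} $B_u$, indexed by a smaller torus $\BB$. Let $B_u^+$ and $B_u^{++}$ be the unions of the blocks whose index is within supremum distance $1$ and $2$ of $u$ respectively. We assign the edge $(x,x+e_i)$ to the block of $x$, so that each block receives at most $h=d(2R)^d$ edges.

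Put $n=\lfloor\ell(\T)/8R\rfloor$, which we assume to be large, and let $\VV=\BB\times\{1,\dots,2n\}$. The elements of $\VV$ are called \emph{sites}, and $\BB\times\{2n\}$ is the \emph{top layer}. In $\BB$ and in $\VV$, two points are adjacent if their supremum distance is $1$. A connected set is \emph{small} if each of its coordinate projections has fewer than $n$ elements, and \emph{large} otherwise. For $S\subseteq\VV$ let $\overline S$ be the set of sites within distance $3$ of $S$. Thus $|\overline S|\le b|S|$, where $b=7^{d+1}$.

Run the dynamics on $\T$ from time $0$, starting from a sample of $\phi_\T$. The configuration $\omega$ at time $(2n+1)t$ again has law $\phi_\T$. We call $[jt,(j+1)t]$ \emph{window $j$}. For a site $\alpha=(u,j)$, let $U_\alpha$ consist of the rings and marks in window $j$ of the edges assigned to $u$. Let $\xi$ consist of the initial sample and of all rings and marks in $[0,t]$. The $U_\alpha$ and $\xi$ are independent. For $S\subseteq\VV$ we write $U_S=(U_\alpha)_{\alpha\in S}$.

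\begin{definition}
Start the upper and lower chains of $B_u^{++}$ at time $(j-1)t$. The site $(u,j)$ is \emph{good} if throughout window $j$ these chains agree on $B_u^+$ and are robust for the pair $B_u\subset B_u^+$. Otherwise it is \emph{bad}. A \emph{cluster} is a connected component of the set of bad sites.
\end{definition}

Whether a site is good depends only on the $U_\alpha$ within distance $2$ of it, and on $\xi$ if $j=1$. If $(u,j)$ is good, then during window $j$ the chain on $\T$ coincides on $B_u^+$ with the two local chains.

\begin{lemma}\label{lem:bad}
For every $\eta>0$ one can choose $k$, independently of $\T$, such that $\PP(\text{all sites of $S$ are bad})\le\eta^{2|S|}$ for all $S\subseteq\VV$.
\end{lemma}

\begin{proof}
Sites at mutual distance at least $5$ use disjoint sets of rings, and $S$ contains at least $9^{-(d+1)}|S|$ such sites. So it suffices to show that the probability that a given site is bad tends to $0$ as $k\to\infty$.

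Measure time from the start of the two local chains. Say that they \emph{fail} at time $s$ if they differ on $B_u^+$ or are not robust. The restriction of $\phi^0$ to a box is a mixture of random-cluster measures with boundary conditions. Hence we can run a stationary chain with this law between the two local chains. By \eqref{eq:robust}, the probability of failure at a fixed time $s\ge t$ is then at most $CR^d(\rho(R,t)+e^{-cR})$.

Let $E$ be the number of edges of $B_u^+$. After the first failure in $[t,2t]$, with probability $e^{-1}$ none of these edges rings for a time $1/E$, and the failure persists. Comparing with the expected duration of failure in $[t,2t+1]$ gives
\[
\PP(\text{the site is bad})\le eE\,(t+1)\cdot CR^d\big(\rho(R,t)+e^{-cR}\big).
\]
This tends to $0$ by Lemma~\ref{lem:MO}.
\end{proof}

\subsection{Locality}
An update requires a connectivity test, which is not a local operation. We show that near a small cluster the test can be made locally, and that large clusters interact only with each other. For $D\subseteq\BB$ let $\partial D$ be the set of points outside $D$ that are adjacent to $D$. The proof of the next lemma is that of Tim\'ar \cite{Tim}.

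\begin{lemma}\label{lem:timar}
Let $D\subset\BB$ be small and connected, and let $\mathcal K$ be a component of $\BB\setminus D$. Then $\mathcal K\cap\partial D$ is connected.
\end{lemma}

\begin{proof}
Suppose that $\mathcal K\cap\partial D$ splits into non-empty sets $F_1,F_2$ with no edge between them. Let $\Pi$ be the set of edges from $D$ to $F_1$. Every triangle contains $0$ or $2$ edges of $\Pi$. The cycle space of $\BB$ over $\Z_2$ is generated by the triangles together with one straight cycle in each coordinate direction. As $D$ is small and $d\ge2$, these straight cycles can be chosen to avoid $D$. So every cycle contains an even number of edges of $\Pi$. But a cycle that leaves $D$ through $F_1$, runs through $\mathcal K$ and returns to $D$ through $F_2$ contains exactly one.
\end{proof}

\begin{lemma}\label{lem:test}
Let $\mathcal D\subseteq\BB$, and let $\zeta$ be a configuration on $\T$ that is regular for $B_u\subset B_u^+$ whenever $u\notin\mathcal D$. Let $D$ be a small component of $\mathcal D$, or the union of all large components of $\mathcal D$. Let $x,y\in B_D:=\bigcup_{u\in D}B_u$. Then whether $x\leftrightarrow y$ in $\zeta$ is decided by a rule that uses only $D$, $x$, $y$ and the states of the edges inside $B_D$ and inside the boxes $B_u^+$ with $u\in\partial D$.
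\end{lemma}

\begin{proof}
Form a graph $\Gamma$ from the open edges among those listed. Then, for each component $\mathcal K$ of $\BB\setminus D$, identify to one vertex all long open paths that are contained in some $B_u^+$ with $u\in\mathcal K\cap\partial D$. We claim that $x\leftrightarrow y$ in $\zeta$ if and only if $x$ and $y$ are connected in $\Gamma$.

Take an open path from $x$ to $y$, and let $\gamma$ be a maximal subpath outside $B_D$. It starts in some $B_u$ and ends in some $B_{u'}$, where $u,u'\in\partial D$ lie in the same component $\mathcal K$. The two edges that join $\gamma$ to $B_D$ lie in $B_u^+$ and $B_{u'}^+$. If $\gamma$ is contained in one of these two boxes, then all its edges belong to $\Gamma$. Otherwise it has a long initial segment in $B_u^+$ and a long final segment in $B^+_{u'}$, so its ends are identified in $\Gamma$. Hence $x$ and $y$ are connected in $\Gamma$.

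For the converse we must show that identified vertices are connected in $\zeta$. If $\beta<\beta_c$ there are no identifications, so let $\beta>\beta_c$. If $u,u'\notin\mathcal D$ are adjacent, then a long open path in $B_{u'}$ lies in both $B_u^+$ and $B_{u'}^+$. So all long open paths in these two boxes are connected to each other. It thus suffices to join any $u,u'\in\mathcal K\cap\partial D$ by a path in $\BB\setminus\mathcal D$. If $D$ is a small component, this is Lemma~\ref{lem:timar}.

Let $D$ be the union of the large components, and take a path from $u$ to $u'$ that avoids $D$. Suppose that it meets a small component $D'$. The complement of the product of the projections of $D'$ lies in a single component $\mathcal K'$ of $\BB\setminus D'$. No large component fits inside this product, so $D\subseteq\mathcal K'$, and hence $u,u'\in\mathcal K'$. Therefore the points just before the first visit and just after the last visit to $D'$ lie in $\mathcal K'\cap\partial D'$. By Lemma~\ref{lem:timar} we can reroute the path through this set, which is disjoint from $\mathcal D$. This reduces the number of components that the path meets, and we repeat until it meets none.
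\end{proof}

For $S\subseteq\VV$ let $H_S$ be the number of open edges of $\omega$ assigned to blocks $u$ with $(u,2n)\in S$. Call $S$ \emph{admissible} if all its components are large. The empty set is admissible.

\begin{lemma}\label{lem:local}
Let $S\subseteq\VV$ be small and connected, or admissible. There is a function $\widetilde H_S$ of $(U_{\overline S},\xi)$ with values in $[0,h|S|]$ such that $\widetilde H_S=H_S$ whenever $S$ is a small cluster or the union of all large clusters. If $S$ is small and meets the top layer, then $\widetilde H_S$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
Suppose that $S$ is a small cluster or the union of all large clusters. Let $S_j=\{u:(u,j)\in S\}$, and call an edge \emph{inner} in window $j$ if both its endpoints lie in $B_{S_j}$. Every site $(u,j)\notin S$ adjacent to $S$ is good. For such a site we read the configuration on $B_u^+$ during window $j$ from its upper chain. This covers the edges with exactly one endpoint in $B_{S_j}$. We compute the inner edges by induction on $j$.

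At the start of window $1$ the whole configuration is a function of $\xi$. If $j\ge2$, an inner edge of window $j$ is either inner in window $j-1$, or has an endpoint in a block $u$ such that $(u,j-1)$ lies outside $S$ and is adjacent to it. In both cases its state at time $jt$ is known.

We now process the rings of the inner edges in window $j$ in order. When $e$ rings, let $\zeta$ be the current configuration with $e$ closed, and let $\mathcal D=\{u:(u,j)\text{ is bad}\}$. By robustness $\zeta$ satisfies the hypothesis of Lemma~\ref{lem:test}. The set $S_j$ is a union of components of $\mathcal D$, and the blocks of the endpoints of $e$ lie in one of them. If this component is small, we take it as $D$. If it is large, then $S$ is the union of all large clusters, and the large components of $\mathcal D$ are exactly those of $S_j$. In that case we take their union as $D$. In both cases Lemma~\ref{lem:test} performs the connectivity test from known data.

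This procedure computes $H_S$ from $(U_{\overline S},\xi)$. We define $\widetilde H_S$ as its output on every outcome, resolving conflicting readings in some fixed way. A small set that meets the top layer lies above layer $n$, and then $\xi$ is not used.
\end{proof}

\subsection{The expansion}

\begin{proof}[Proof of Theorem~\ref{thm:away}]
Let $\eta\in(0,1/2)$ be small, depending only on $d$, and choose $k$ as in Lemma~\ref{lem:bad}. Let $|z|\le\eta/h$ and $c=1/(20R)$. If $|\T|\le e^{c\ell(\T)}$ and $\ell(\T)$ is large, then
\begin{equation}\label{eq:balance}
|\VV|\le2n|\T|\le2^n .
\end{equation}
Put $\Delta=3^{d+1}$. Each site lies in at most $(e\Delta)^m$ connected sets of size $m$.

\emph{Step 1: small clusters.} A \emph{cell} is either a single good site of the top layer, or a small cluster that meets the top layer. For a connected set $S\subseteq\VV$ let
\[
f_S=\mathbf 1[S\text{ is a cell}]\,\big(e^{zH_S}-1\big).
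\]
By Lemma~\ref{lem:local} this is a function of $U_{\overline S}$. We have $|f_S|\le2\eta$ if $S$ is a good site, and $|f_S|\le2^{|S|}$ in general. Let $\mathcal L$ be the union of the large clusters. Then
\[
e^{z|\omega|}=X\,e^{zH_{\mathcal L}},\qquad X=\prod_S(1+f_S).
\]

For $A\subseteq\VV$ let $W_A=\sum_{\mathcal F}\prod_{S\in\mathcal F}f_S$. The sum runs over the non-empty families $\mathcal F$ for which the sets $\overline S$ with $S\in\mathcal F$ have union $A$ and a connected intersection graph. Then $W_A$ is a function of $U_A$, and it vanishes unless $A$ is connected. Expanding the product gives
\[
X=\sum_{\{A_i\}\text{ pairwise disjoint}}\ \prod_iW_{A_i}.
\]
For a given outcome, a non-zero term of $W_A$ is determined by the union $S_1$ of its good cells and the union $S_2$ of its bad cells. These are disjoint subsets of $A$ with $|S_1|+|S_2|\ge|A|/b$. Hence
\[
|W_A|\le\sum_{(S_1,S_2)}(2\eta)^{|S_1|}\,2^{|S_2|}\,\mathbf 1[\text{all sites of $S_2$ are bad}],
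\]
and Lemma~\ref{lem:bad} gives $\|W_A\|_2\le\big(3(2\eta)^{1/b}\big)^{|A|}$. For small $\eta$ we therefore have
\begin{equation}\label{eq:KP}
\sum_{A\ni\alpha}2^{|A|}\|W_A\|_2\le1\qquad\text{for all }\alpha\in\VV .
\end{equation}

For $F\subseteq\VV$ let $\Xi(F)$ be the sum of $\prod_i\E W_{A_i}$ over all families of pairwise disjoint subsets of $\VV\setminus F$. By independence $\E X=\Xi(\emptyset)$. We claim that
\begin{equation}\label{eq:ratio}
0<|\Xi(F\cup\{\alpha\})|\le2|\Xi(F)|\qquad(\alpha\notin F).
\end{equation}
This is Dobrushin's induction \cite{Dob}, running downwards from $\Xi(\VV)=1$. We have
\[
\Xi(F)=\Xi(F\cup\{\alpha\})+\sum_{A\ni\alpha,\ A\cap F=\emptyset}\E W_A\cdot\Xi(F\cup A).
\]
By the induction hypothesis $|\Xi(F\cup A)|\le2^{|A|-1}|\Xi(F\cup\{\alpha\})|$. By \eqref{eq:KP} the sum has modulus at most $\frac12|\Xi(F\cup\{\alpha\})|$, which proves \eqref{eq:ratio}. In particular $\E X\ne0$.

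\emph{Step 2: inserting an observable.} Let $Y$ be a bounded function of $(U_F,\xi)$. Separating the sets $A_i$ that meet $F$ from the others gives
\[
\E[YX]=\sum_{\substack{\{A_i\}\text{ pairwise disjoint}\\ A_i\cap F\ne\emptyset}}\E\Big[Y\prod_iW_{A_i}\Big]\;\Xi\Big(F\cup\bigcup_iA_i\Big).
\]
By Cauchy--Schwarz and independence, the expectation on the right has modulus at most $\|Y\|_2\prod_i\|W_{A_i}\|_2$. From \eqref{eq:ratio} and \eqref{eq:KP} we obtain
\begin{equation}\label{eq:insert}
\frac{|\E[YX]|}{|\E X|}\le\|Y\|_2\,2^{|F|}\prod_{\alpha\in F}\Big(1+\sum_{A\ni\alpha}2^{|A|}\|W_A\|_2\Big)\le4^{|F|}\,\|Y\|_2 .
\end{equation}

\emph{Step 3: large clusters.} For an admissible set $S$ let $\#S$ be its number of components, and define
\[
Y_S=\mathbf 1[\text{every component of $S$ is a cluster}]\ \sum_{S'}(-1)^{\#S-\#S'}e^{z\widetilde H_{S'}},
\]
where $S'$ runs over all unions of components of $S$. Then $Y_\emptyset=1$. By M\"obius inversion and Lemma~\ref{lem:local},
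\[
\sum_{S\text{ admissible}}Y_S=e^{z\widetilde H_{\mathcal L}}=e^{zH_{\mathcal L}}.
\]
Each $Y_S$ is a function of $(U_{\overline S},\xi)$, and Lemma~\ref{lem:bad} gives $\|Y_S\|_2\le(4\eta)^{|S|}$.

We count admissible sets in the way that large contours are counted in \cite{BBPR}. An admissible set of size $m$ has at most $m/n$ components. There are at most $2^m$ choices for their sizes, at most $|\VV|^{m/n}$ choices for one site in each, and then at most $(e\Delta)^m$ choices for the components themselves. By \eqref{eq:balance} the total is at most $(4e\Delta)^m$. Applying \eqref{eq:insert} with $F=\overline S$ we conclude that
\[
\Big|\frac{\E\,e^{z|\omega|}}{\E X}-1\Big|\le\sum_{m\ge1}\big(16e\Delta\,4^b\eta\big)^m\le\frac12
\]
for small $\eta$. This proves \eqref{eq:goal}.
\end{proof}

\begin{theorem*}[Second part of Main Theorem]
For the Ising model with $d\ge2$ and for the Potts model with $d=2$, the zeros of any subexponential sequence of tori accumulate at $\beta_c$ and at no other point of $(0,\infty)$.
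\end{theorem*}

\begin{proof}
A subexponential sequence has $\ell(\T_k)\to\infty$, so its zeros accumulate at $\beta_c$ by the first part. Let $\beta\ne\beta_c$ be positive. All but finitely many $\T_k$ satisfy the hypothesis of Theorem~\ref{thm:away}, and the remaining partition functions are continuous and non-zero at $\beta$. So some neighborhood of $\beta$ contains no zeros.
\end{proof}

\end{document}
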